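\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\E{{\mathbb E}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\def\sgn{\operatorname{sgn}}
\def\PSL{\mathrm{PSL}}
\def\cb{\mathrm{cb}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Hilbert transforms on hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hyperplane in $\HH^n$ defines a Hilbert transform on every lattice of isometries. For $n\ge3$ we show that this transform is bounded on all the noncommutative $L^p$ spaces, $1<p<\infty$, if and only if the hyperplane covers a totally geodesic hypersurface of finite volume. For $n=3$ this answers, for all lattices, a question of Gonz\'alez-P\'erez, Parcet and Xia.

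For cocompact lattices we also determine which $C^1$ domains in the sphere at infinity come from bounded idempotent multipliers.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{GPX}, Gonz\'alez-P\'erez, Parcet and Xia studied Hilbert transforms that arise from group actions, extending the work of Mei and Ricard \cite{MR} on free groups. Their main geometric example is the following. Let $\Gamma$ be a lattice of orientation preserving isometries of $\HH^n$, let $o\in\HH^n$, and let $P$ be a co-oriented hyperplane. Put $m_P(\gamma)=1$, $0$ or $-1$ according to whether $\gamma o$ lies on the positive side of $P$, on $P$, or on the negative side. The \emph{Hilbert transform} of $P$ is the Fourier multiplier
$$T_P\colon\ \sum x_\gamma\lambda(\gamma)\longmapsto\sum m_P(\gamma)\,x_\gamma\lambda(\gamma),$$
where $\lambda$ is the left regular representation. One would like to know when $T_P$ is bounded on the $L^p$ spaces of the von Neumann algebra $\cL\Gamma$.

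For a standard choice of $o$ and $P$ in $\HH^3$, boundedness on $\PSL_2(\Z[i])$ is proved in \cite{GPX}, where it is asked what happens for $\PSL_2(\C)$ and for its other lattices. P\'erez Garc\'ia \cite{PG} proved boundedness on the lattices $\PSL_2(\Z[\sqrt{-d}])$. In the other direction, Parcet, de la Salle and Tablate \cite{PST} showed that on the Lie group itself the transform is not completely bounded for $p\ne2$. As the examples just mentioned show, this does not pass to lattices. Here we give the answer for every lattice and every hyperplane. Call $P$ \emph{closed} if its stabilizer in $\Gamma$ acts on $P$ with finite covolume.

\begin{thm}[Theorems \ref{bounded}, \ref{unbounded}]\label{main}
Let $n\ge3$, and let $\Gamma$, $o$ and $P$ be as above. The following are equivalent:
\begin{enumerate}[(1)]
\item $P$ is closed;
\item $T_P$ is completely bounded on $L^p(\cL\Gamma)$ for all $1<p<\infty$;
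\item $T_P$ is bounded on $L^4(\cL\Gamma)$;
\item $T_P$ is completely bounded on $L^p(\cL\Gamma)$ for some $p\in(1,\infty)\setminus\{2\}$.
\end{enumerate}
If $n\ge4$, or if $\Gamma$ is not cocompact, they are also equivalent to:
\begin{enumerate}
\item[(5)] $T_P$ is bounded on $L^p(\cL\Gamma)$ for some $p\in(1,\infty)\setminus\{2\}$.
\end{enumerate}
\end{thm}

The theorem leaves one case open. If $\Gamma$ is cocompact, $n=3$ and $P$ is not closed, we do not know whether $T_P$ can be bounded for some $p\ne2$ with $4/3<p<4$. A dichotomy of the same type was found by Parcet and Rogers \cite{PR} for orthogonal actions on $\R^n$, where a twisted Hilbert transform is bounded exactly when its direction has finite orbit.

If $P$ is closed, its translates under a suitable finite index subgroup are equal or disjoint. The Cotlar identity of \cite{MR,GPX} then holds on that subgroup, even if it fails on $\Gamma$. If $P$ is not closed, its translates are dense by the theorems of Ratner and Shah, and $(4)\Rightarrow(1)$ follows rather directly from \cite{PST}.

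The main difficulty is $(3)\Rightarrow(1)$. The obstruction in \cite{PST} is seen by cutting a group element into two factors and estimating a Schatten norm. With scalar coefficients that Schatten norm is dominated by the $L^2$ norm, on which $T_P$ is a contraction. Moreover a cocompact lattice has no subgroup $\Z^2$ to which Fefferman's theorem could be applied. We get around this with \emph{chains}. These are long products in $\Gamma$ whose position relative to $P$ is a prescribed sum of interactions between consecutive factors. All the cuts of a chain contribute to the $L^4$ norm, and together they outweigh the $L^2$ norm.

In the last section we show that only finitely many orbits of hyperplanes satisfy a given norm bound. We use this to prove that, for a cocompact lattice, a $C^1$ domain at infinity comes from a bounded idempotent multiplier only if it is bounded by the limit spheres of closed hyperplanes (Theorem \ref{domains}). Combining Theorem \ref{main} with \cite{BFMS}, we also see that a lattice with infinitely many inequivalent bounded Hilbert transforms is arithmetic (Corollary \ref{arith}).

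Apart from standard facts, the equivalence of (1), (2) and (3) relies only on Moore's ergodicity theorem and the Ratner--Shah theorem. The other results we need are stated where they are used.

\section{Multipliers}

Throughout, $n\ge3$ and $\Gamma$ is a lattice in $G=\mathrm{SO}_0(n,1)$. Let $\R^{n,1}$ have an orthogonal basis $e_1,\dots,e_n,o$ with $\ip{e_i}{e_i}=1$ and $\ip oo=-1$, and let $\HH^n$ be the sheet of the hyperboloid through $o$. Co-oriented hyperplanes are parametrized by
$$\cD=\{\nu:\ip\nu\nu=1\}=G/\mathrm{SO}_0(n-1,1),\qquad P_\nu=\nu^\perp\cap\HH^n .$$
For $z\in\HH^n$, the number $\ip\nu z$ is the hyperbolic sine of the signed distance from $P_\nu$ to $z$. We write $m_\nu(\gamma)=\sgn\ip\nu{\gamma o}$ and denote the corresponding multiplier by $T_\nu$. We call $\nu$ closed if $P_\nu$ is, and we write $\Gamma_\nu$ for the stabilizer of $\nu$.

For $x\in\C\Gamma$ let $\|x\|_p=\operatorname{tr}(|x|^p)^{1/p}$, where $\operatorname{tr}$ is the canonical trace on $\cL\Gamma$. For $x\in M_N\otimes\C\Gamma$ we use $\operatorname{Tr}\otimes\operatorname{tr}$. Given a bounded function $m\colon\Gamma\to\R$, let $\|m\|_p\in[0,\infty]$ be the norm of its multiplier on $\C\Gamma$. Let $\|m\|_{p,\cb}$ be the supremum over $N$ of the norms on $M_N\otimes\C\Gamma$. Both norms have the following standard properties; see \cite{PX} for background.
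\begin{enumerate}[{\bf (M 1)}]
\item They are submultiplicative and invariant under left and right translation of $m$.
\item The indicator of a subgroup has norm $1$. Extending a symbol by zero from a subgroup preserves its norm.
\item They equal $\sup|m|$ for $p=2$. The set of $p\in(1,\infty)$ for which they are finite is an interval that is invariant under $p\mapsto p/(p-1)$.
\end{enumerate}

A lower bound for a norm is witnessed on a finite set, so it survives a small perturbation of the hyperplane. We record this as follows.

\begin{definition}
For $K,r\ge0$, let $\cU(p,K,r)$ be the set of $\nu\in\cD$ for which there is $x\in\C\Gamma$, supported in $\{\gamma:|\ip\nu{\gamma o}|>r\}$, with $\|T_\nu x\|_p>K\|x\|_p$. Define $\cU_\cb(p,K,r)$ in the same way, allowing matrix coefficients.
\end{definition}

\begin{lemma}\label{open}
The sets $\cU(p,K,r)$ and $\cU_\cb(p,K,r)$ are open, and they are invariant under $\Gamma$ and under $\nu\mapsto-\nu$.
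\end{lemma}

\begin{proof}
A witness $x$ for $\nu$ is also a witness for $-\nu$ and for every $\nu'$ near $\nu$, since $m_{\nu'}=m_\nu$ on its support. The element $\lambda(\gamma)x$ is a witness for $\gamma\nu$.
\end{proof}

\section{Closed hyperplanes}

In this section $\nu$ is closed and $P=P_\nu$. Recall that the orbit $\Gamma\nu$ is then closed and discrete in $\cD$. Equivalently, only finitely many translates of $P$ meet any compact set.

We first remove the crossings between translates of $P$. Results of this kind are due to Long \cite{Long} and Bergeron \cite{Ber}, and we include a proof in the form that we need.

\begin{lemma}\label{disjoint}
There is a finite index subgroup $\Lambda<\Gamma$ such that every $\gamma\in\Lambda$ satisfies $\gamma\nu=\nu$ or $\gamma P\cap P=\emptyset$.
\end{lemma}

\begin{proof}
Let $C=\{\ip\nu{\gamma\nu}:\gamma\in\Gamma\}\cap(-1,1)$. We claim that $C$ is finite. There is a $\Gamma_\nu$-invariant, possibly empty, family of disjoint open horoballs in $P$ whose complement is $\Gamma_\nu Q$ with $Q$ compact. If $|\ip\nu{\gamma\nu}|<1$, then $P\cap\gamma P$ contains a complete geodesic, because $n\ge3$. A complete geodesic does not lie in a horoball, so it meets $\Gamma_\nu Q$. Multiplying $\gamma$ on the left by an element of $\Gamma_\nu$, which does not change $\ip\nu{\gamma\nu}$, we can assume that $\gamma P$ meets $Q$. This leaves finitely many possibilities for $\gamma\nu$, which proves the claim.

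The group $\Gamma$ is finitely generated. So the entries of its matrices and the coordinates of $\nu$ lie in a finitely generated subring of $\R$. Such a ring has a homomorphism to a finite field that does not kill the nonzero element $\prod_{c\in C\cup\{-1\}}(1-c)$. Let $\Lambda$ be the kernel of the induced homomorphism on $\Gamma$. For $\gamma\in\Lambda$ the number $\ip\nu{\gamma\nu}$ maps to $1$, so it is not in $[-1,1)$. Finally, $P_\mu$ meets $P_\nu$ only if $|\ip\mu\nu|<1$ or $\mu=\pm\nu$.
\end{proof}

The next lemma is the Cotlar argument of Mei and Ricard \cite{MR}, in the geometric form given in \cite{GPX}.

\begin{lemma}\label{cotlar}
Let $o'\in P$, and define $m(\gamma)=\sgn\ip\nu{\gamma o'}$ for $\gamma\in\Lambda$. Then $\|m\|_{p,\cb}<\infty$ for $1<p<\infty$.
\end{lemma}

\begin{proof}
Let $\Lambda_0=\Lambda\cap\Gamma_\nu$. The function $m$ is left $\Lambda_0$-invariant, and it vanishes exactly on $\Lambda_0$. Let $g,h\in\Lambda$ and $k=gh^{-1}$.

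Suppose $k\notin\Lambda_0$, and let $H$ be the closed half-space bounded by $P$ that misses $kP$. If $m(g)\ne m(k)$, then both $go'$ and $o'$ lie in $H$, and hence on the same side of $kP$. This says that $m(h)=m(k^{-1})$. So in either case $(m(g)-m(k))(m(h)-m(k^{-1}))=0$, that is,
$$m(g)m(h)=m(k^{-1})m(g)+m(k)m(h)-m(k)m(k^{-1}).$$
If $k\in\Lambda_0$, the right side is $0$ and the left side is $1-1_{\Lambda_0}(h)$.

Let $T$, $T'$ and $E$ be the multipliers with symbols $m(k)$, $m(k^{-1})$ and $1_{\Lambda_0}(k)$. For $x\in M_N\otimes\C\Lambda$ and $y=Tx$ we have shown that
$$yy^*=T'(yx^*)+T(xy^*)-TT'(xx^*)+E\big(x(x-Ex)^*\big).$$
Suppose $c=\|m\|_{p,\cb}$ is finite. Since $T'z=(Tz^*)^*$, H\"older's inequality gives
$$\|y\|_{2p}^2\le2c\|x\|_{2p}\|y\|_{2p}+(c^2+2)\|x\|_{2p}^2,$$
so $\|m\|_{2p,\cb}$ is finite. Now start from $p=2$ and use (M 3).
\end{proof}

\begin{thm}\label{bounded}
If $\nu$ is closed then $\|m_\nu\|_{p,\cb}<\infty$ for $1<p<\infty$.
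\end{thm}

\begin{proof}
By (M 1) and (M 2) it is enough to treat each of the finitely many cosets $\Lambda\delta$. So consider the symbol $\gamma\mapsto\sgn\ip\nu{\gamma\delta o}$ on $\Lambda$. It agrees with the symbol $m$ of Lemma \ref{cotlar} unless $\gamma^{-1}P$ meets the segment $[o',\delta o]$, which happens only on finitely many cosets $\Lambda_0\gamma$. Both symbols are constant on these cosets. So their difference is a finite linear combination of indicators of cosets, each of norm $1$.
\end{proof}

\section{Chains}

This section proves the following estimate. Note that we are free to choose the hyperplane.

\begin{thm}\label{L4}
For all $K$ and $r$, the set $\cU(4,K,r)$ is not empty.
\end{thm}

\subsection{Adding one factor}

Let $e=e_3-o$. This is a null vector with $\ip eo=1$. Let $u_s$ be a unipotent one-parameter subgroup of $G$ with
$$u_se=e,\qquad u_se_2=e_2,\qquad u_se_1=e_1-se.$$
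As $|s|\to\infty$, the point $u_sz$ tends to $[e]\in\partial\HH^n$, uniformly for $z$ in a compact subset of $\HH^n$. Since $n\ge3$, the group $G$ is transitive on orthogonal pairs $(\zeta,\nu)\in Ge\times\cD$.

\begin{definition}
Let $Z\subset\Gamma$ be finite. A finite family $(\gamma_a)_{a\in A}$ in $\Gamma$ is \emph{free over $Z$} if a relation
\begin{equation}\label{relation}
(\gamma_az_1)(\gamma_bz_2)^{-1}(\gamma_cz_3)(\gamma_dz_4)^{-1}=1,\qquad z_i\in Z,
\end{equation}
holds only when $b=c$ and $a=d$, or when $(a,z_1)=(b,z_2)$ and $(c,z_3)=(d,z_4)$.
\end{definition}

Taking $c=d=a$ and $z_3=z_4$, we see that $(a,z)\mapsto\gamma_az$ is then injective. The following lemma produces free families in prescribed positions.

\begin{lemma}\label{extend}
Let $Z\subset\Gamma$ and $A$ be finite sets. For $a\in A$ let $O_a\subset G$ be a nonempty open set and let $I_a\subset\R$ be a nonempty open interval. Then there is $g\in G$ with the following property. For every large $R$ there are $h_a\in O_a$ and $s_a\in RI_a$ such that the elements
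$$\gamma_a=g\,u_{s_a}h_a^{-1}$$
lie in $\Gamma$ and are free over $Z$.
\end{lemma}

\begin{proof}
Shrink the $I_a$ so that they have disjoint compact closures. Let $F=ZZ^{-1}$. A nontrivial element of $G$ has nowhere dense fixed set in $\partial\HH^n$. So we can shrink the $O_a$ to relatively compact sets for which the compact sets $V_a=\overline{O_a}\,[e]$ satisfy
\begin{equation}\label{apart}
fV_b\cap V_a=\emptyset\quad\text{for }f\in F,\text{ unless }f=1\text{ and }a=b.
\end{equation}

By Moore's theorem \cite{Moore} the flow $u_s$ is ergodic on $\Gamma\backslash G$. By Birkhoff's theorem there is $g$ such that $\Gamma gu_s$ visits each $\Gamma O_a$ with the same positive asymptotic frequency in both time directions. For large $R$ there is therefore a visit at some time $s_a\in RI_a$. This gives $gu_{s_a}=\gamma_ah_a$ with $\gamma_a\in\Gamma$ and $h_a\in O_a$.

If $b\ne c$, then $\gamma_b^{-1}\gamma_c=h_bu_{s_c-s_b}h_c^{-1}$ and $|s_c-s_b|\to\infty$ as $R\to\infty$. So for each $z\in\HH^n$, the points $\gamma_b^{-1}\gamma_cz$ accumulate only in $V_b$. Suppose that \eqref{relation} holds for a sequence $R\to\infty$, with the same indices and the same $z_i$. Putting $f_1=z_1z_2^{-1}$ and $f_2=z_3z_4^{-1}$, it reads
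$$f_1\gamma_b^{-1}\gamma_cf_2=\gamma_a^{-1}\gamma_d.$$
The left side is bounded exactly when $b=c$, and the right side exactly when $a=d$. So these two conditions are equivalent. If both fail, we apply the two sides to $o$ and find that $f_1V_b$ meets $V_a$. Applying their inverses, we find that $f_2^{-1}V_c$ meets $V_d$. By \eqref{apart} we get $f_1=f_2=1$, $a=b$ and $c=d$. There are only finitely many relations to consider, so the family is free over $Z$ for large $R$.
\end{proof}

Observe that these elements satisfy
\begin{equation}\label{pull}
\gamma_a^{-1}ge=h_ae,\qquad\gamma_a^{-1}ge_2=h_ae_2,\qquad\gamma_a^{-1}ge_1=h_ae_1+s_ah_ae.
\end{equation}

\subsection{Building a chain}

Let $A_0,\dots,A_d$ be disjoint nonempty finite sets of \emph{letters}. A \emph{word} is an element $w=a_0\cdots a_d$ of $\mathbf A=A_0\times\dots\times A_d$.

\begin{definition}
A \emph{chain} is a choice of $\gamma_a\in\Gamma$ for every letter such that, for each $i$, the family $(\gamma_a)_{a\in A_i}$ is free over the set of products $\gamma_{a_{i+1}}\cdots\gamma_{a_d}$. For $i=d$ this set is $\{1\}$. We write $\gamma_w=\gamma_{a_0}\cdots\gamma_{a_d}$.
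\end{definition}

Suppose that every letter $a$ carries three real labels $\xi(a)$, $\theta(a)$ and $\tau(a)$. For a word $w$ put $\xi(w)=\xi(a_0)$ and
$$S(w)=\sum_{i=0}^d\tau(a_i)+\sum_{i=1}^d\theta(a_{i-1})\xi(a_i).$$
The next proposition says that every such function can be read off from a hyperplane. The vectors $\zeta$ and $\eta$ are needed only for the induction.

\begin{prop}\label{realize}
For any labels and any $\epsilon>0$ there are a chain and mutually orthogonal vectors $\nu\in\cD$, $\zeta\in Ge$ and $\eta$, with $0<\ip\eta\eta<\epsilon$, such that for all words $w$
$$|\ip\nu{\gamma_wo}-S(w)|<\epsilon,\qquad|\ip\zeta{\gamma_wo}-1|<\epsilon,\qquad|\ip\eta{\gamma_wo}-\xi(w)|<\epsilon.$$
\end{prop}

\begin{proof}
We induct on the number of alphabets. For the empty word set $S=\xi=0$, and take $\nu=e_2$, $\zeta=e$ and $\eta$ a small multiple of $e_1$.

Assume that the statement holds for $A_1,\dots,A_d$ with error $\epsilon'<1$. Below, $w$ ranges over $A_1\times\dots\times A_d$, and the implied constants depend only on the labels. For $a\in A_0$ let
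$$\nu_a=\frac{\nu+\theta(a)\eta}{\sqrt{1+\theta(a)^2\ip\eta\eta}}+\tau(a)\zeta.$$
This vector lies in $\cD$ and is orthogonal to $\zeta$, so some $h\in G$ has $he=\zeta$ and $he_2=\nu_a$. Since $S(aw)=S(w)+\theta(a)\xi(w)+\tau(a)$, we have
$$\ip{he_2}{\gamma_wo}=S(aw)+O(\epsilon'),\qquad\ip{he}{\gamma_wo}=1+O(\epsilon').$$
Let $O_a$ be a relatively compact open neighborhood of $h$ on which these estimates still hold, and let $I_a=(\xi(a)-\epsilon',\xi(a)+\epsilon')$. Apply Lemma \ref{extend} with $Z=\{\gamma_w\}$, and put
$$\nu'=ge_2,\qquad\zeta'=ge,\qquad\eta'=ge_1/R.$$
By \eqref{pull} we get $\ip{\nu'}{\gamma_{aw}o}=S(aw)+O(\epsilon')$ and $\ip{\zeta'}{\gamma_{aw}o}=1+O(\epsilon')$. For large $R$ we also get
$$\ip{\eta'}{\gamma_{aw}o}=\frac1R\ip{h_ae_1}{\gamma_wo}+\frac{s_a}R\ip{h_ae}{\gamma_wo}=\xi(a)+O(\epsilon').$$
It remains to take $\epsilon'$ small and then $R$ large.
\end{proof}

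\subsection{The fourth moment}

Given a chain and $f\colon\mathbf A\to\R$, let $x_f=\sum_wf(w)\lambda(\gamma_w)$. The $L^4$ norm of $x_f$ has one term for each way of cutting a word. This is an elementary case of the decomposition behind the Khintchine inequalities for free groups \cite{PP}.

\begin{lemma}\label{moment}
For $1\le k\le d+1$ choose $v,v'\in A_0\times\dots\times A_{k-1}$ and $w,w'\in A_k\times\dots\times A_d$ uniformly and independently. Let $\chi$ be the indicator of the event that $v$ and $v'$ end in different letters, and let $\E_k$ denote the expectation. Then
$$\frac{\|x_f\|_4^4}{|\mathbf A|^2}=(\E f^2)^2+\sum_{k=1}^{d+1}\E_k\big[\chi\,f(vw)f(vw')f(v'w)f(v'w')\big].$$
\end{lemma}

\begin{proof}
The number $\|x_f\|_4^4$ is the sum of $\prod f(w_i)$ over all quadruples of words with $\gamma_{w_1}\gamma_{w_2}^{-1}\gamma_{w_3}\gamma_{w_4}^{-1}=1$. By induction on the length, $w\mapsto\gamma_w$ is injective and each such relation already holds in the free group on the letters. Indeed, in the first case after \eqref{relation} it is conjugate to a relation between shorter words, and in the second case $w_1=w_2$ and $w_3=w_4$.

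So we may compute in the free group. There $x_fx_f^*$ has coefficient $\sum f^2$ at the identity. Every other element of its support is uniquely of the form $vv'^{-1}$, where $v$ and $v'$ are prefixes of equal length that end in different letters. Its coefficient is $\sum_wf(vw)f(v'w)$. The formula follows by summing the squares of the coefficients.
\end{proof}

We now choose the labels so that the right side becomes a weighted norm on the line. For a real function $\psi\in C_c^\infty(-1,1)$ let
$$J(\psi)=\frac1{2\pi}\int_\R\frac{|\hat\psi(t)|^4}{\sqrt{1+4t^2}}\,dt,\qquad\hat\psi(t)=\int\psi(s)e^{-its}\,ds.$$

\begin{lemma}\label{limit}
Let $\psi_1,\psi_2\in C_c^\infty(-1,1)$ be real, with $J(\psi_2)>K^4J(\psi_1)$. Then there are labeled alphabets $A_0,\dots,A_d$ such that $\|x_{\psi_2\circ S}\|_4>K\|x_{\psi_1\circ S}\|_4$ for every chain.
\end{lemma}

\begin{proof}
Fix $d\ge1$ and let $W=d^{3/4}$. Consider independent random labels as follows. All $\xi_i$ and $\theta_i$ are standard Gaussians, $\tau_0$ is uniform in $[0,W]$, $\tau_d$ is uniform in $[-W,0]$, and the other $\tau_i$ are $0$. Take alphabets whose sizes tend to infinity and whose label distributions converge weakly to these laws. For $\psi=\psi_1$ or $\psi_2$, the function $f=\psi\circ S$ is a bounded continuous function of the labels, and $\chi=1$ with probability tending to $1$. So the right side in Lemma \ref{moment} converges to
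$$N_d(\psi)=2(\E f^2)^2+\sum_{k=1}^dQ_k,\qquad Q_k=\E_k\big[f(vw)f(vw')f(v'w)f(v'w')\big],$$
where the expectations are now over the random labels. It is therefore enough to show that $W^3N_d(\psi)/d\to J(\psi)$ as $d\to\infty$. Below, implied constants depend only on $\psi$.

Integrating over $\tau_0$ gives $\E f^2=O(1/W)$. To estimate $Q_k$, write $\theta=\theta_{k-1}$, $\xi=\xi_k$ and $S(vw)=\alpha+\theta\xi+\beta$, where
$$\alpha=\tau_0+B,\quad B=\sum_{1\le i<k}\theta_{i-1}\xi_i,\qquad\beta=\tau_d+C,\quad C=\sum_{k<i\le d}\theta_{i-1}\xi_i.$$
We use primes for the same quantities attached to $v'$ and $w'$. Then $W^4Q_k$ is the expectation, over the Gaussians, of the integral of
$$\psi(\alpha+\theta\xi+\beta)\,\psi(\alpha+\theta\xi'+\beta')\,\psi(\alpha'+\theta'\xi+\beta)\,\psi(\alpha'+\theta'\xi'+\beta')$$
over the region where $\alpha-B,\ \alpha'-B'\in[0,W]$ and $\beta-C,\ \beta'-C'\in[-W,0]$.

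For fixed $\alpha$, the integral over all $(\alpha',\beta,\beta')\in\R^3$ equals
$$\kappa(\Delta)=\int_{\R^3}\psi(s_1)\psi(s_2)\psi(s_3)\psi(s_2+s_3-s_1+\Delta)\,ds=\frac1{2\pi}\int|\hat\psi(t)|^4e^{it\Delta}\,dt,$$
where $\Delta=(\theta-\theta')(\xi-\xi')$. The integral of the absolute value is $O(1)$. Put
$$M=2+|B|+|B'|+|C|+|C'|+(|\theta|+|\theta'|)(|\xi|+|\xi'|).$$
If $\alpha\in[M,W-M]$, all four constraints hold automatically wherever the integrand is nonzero. The remaining values of $\alpha$ in $B+[0,W]$ have measure at most $2M$. So the constrained integral is $W\kappa(\Delta)+O(M)$.

The sums $B$ and $C$ have mean zero and variance at most $d$, so $\E M=O(\sqrt d)$. Also $\E e^{it\Delta}=(1+4t^2)^{-1/2}$, so $\E\kappa(\Delta)=J(\psi)$. Altogether,
$$\frac{W^3}dN_d(\psi)=J(\psi)+O\Big(\frac{\sqrt d}W\Big)+O\Big(\frac Wd\Big),$$
and both error terms tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{L4}]
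Let $\phi_2\ge0$ be a nonzero smooth function supported in $[1,2]$, and let $\phi_1(s)=\phi_2(s)-\phi_2(-s)$. For $0<\delta<1/2$ put $\psi_i(s)=\phi_i(s/\delta)$. Then
$$J(\psi_i)=\frac{\delta^4}{2\pi}\int\frac{|\hat\phi_i(t)|^4}{\sqrt{\delta^2+4t^2}}\,dt.$$
As $\delta\to0$ the integral stays bounded for $i=1$, since $\hat\phi_1(0)=0$. It tends to infinity for $i=2$, since $\hat\phi_2(0)\ne0$. Fix $\delta$ with $J(\psi_2)>K^4J(\psi_1)$, and take the alphabets from Lemma \ref{limit}.

Choose $c$ with $c\delta>r+1$. Apply Proposition \ref{realize} with $\epsilon=1$ to the labels $\xi,c\theta,c\tau$, so that $|\ip\nu{\gamma_wo}-cS(w)|<1$. If $\psi_1(S(w))\ne0$ then $|S(w)|\ge\delta$. Hence $|\ip\nu{\gamma_wo}|>r$ and $m_\nu(\gamma_w)=\sgn S(w)$. So $x=x_{\psi_1\circ S}$ has the required support, and $x+T_\nu x=2x_{\psi_2\circ S}$. We may assume $K\ge1$, and then
$$\|T_\nu x\|_4>(2K-1)\|x\|_4\ge K\|x\|_4.\qedhere$$
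\end{proof}

\section{Other exponents}

In this section we fix $2<p\le4$ and $K\ge0$. We use the theorem of Parcet, de la Salle and Tablate \cite{PST} that the Schur multiplier with symbol $\sgn\ip\alpha\beta$, for $\alpha,\beta\in S^2$, is unbounded on the Schatten class $S_p(L^2(S^2))$. We need it in a finite form.

\begin{lemma}\label{sphere}
There are unit vectors $\alpha_i,\beta_j\in\R^3$, with $1\le i,j\le q$, and a $q\times q$ matrix $X$, such that all the $\epsilon_{ij}=\sgn\ip{\alpha_i}{\beta_j}$ are nonzero and $\|(\epsilon_{ij}X_{ij})\|_p>K\|X\|_p$.
\end{lemma}

\begin{proof}
Suppose not. Consider a kernel that is constant on products of cells of a finite partition of $S^2$. Refine the partition, and replace the symbol on each product of cells by its value at a pair of sample points, chosen so that no value is zero. On such step kernels the Schatten norm is that of a finite matrix with rescaled rows and columns. So the step symbol multiplies the norm by at most $K$. As the mesh tends to $0$ the step symbols converge almost everywhere, and the resulting operators converge in $S_2$, hence in $S_p$. Step kernels are dense in $S_p$, so this contradicts \cite{PST}.
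\end{proof}

\begin{prop}\label{cb}
The set $\cU_\cb(p,K,0)$ is not empty.
\end{prop}

\begin{proof}
Regard $\R^3$ as the span of $e_1,e_2,e_3$. The orbit $\Gamma o$ accumulates on all of $\partial\HH^n$, so there are $b_j\in\Gamma$ with $\sgn\ip{\alpha_i}{b_jo}=\epsilon_{ij}$. By Lemma \ref{extend} and \eqref{pull} there are $\nu=ge_2$ and $a_i\in\Gamma$ with $a_i^{-1}\nu$ so close to $\alpha_i$ that $m_\nu(a_ib_j)=\epsilon_{ij}$. For any scalar matrix $Y$, the matrix $(Y_{ij}\lambda(a_ib_j))$ is obtained from $Y\otimes1$ by multiplying on both sides by diagonal unitaries. So it has norm $\|Y\|_p$, and $Y=X$ gives a witness.
\end{proof}

When $n\ge4$, the hyperplanes that contain a given axis already realize the signs $\epsilon_{ij}$. A long sum along the axis can then replace the matrix coefficients.

\begin{prop}\label{high}
If $n\ge4$ then $\cU(p,K,0)$ is not empty.
\end{prop}

\begin{proof}
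Let $\sigma\in\Gamma$ be loxodromic, let $V\subset\R^{n,1}$ be the plane spanned by its axis, and let $\pi$ be the orthogonal projection to $V^\perp$. The space $V^\perp$ is Euclidean of dimension at least $3$, and we regard the $\alpha_i$ and $\beta_j$ as vectors in it. Choose $b_j\in\Gamma$ so that $\pi(b_jo)$ points nearly in the direction $\beta_j$ and the lengths $|\pi(b_jo)|$ are distinct.

For $j\ne l$ the element $b_jb_l^{-1}$ does not preserve $V$, since it does not preserve $|\pi|$. So it does not conjugate a nontrivial power of $\sigma$ to a power of $\sigma$. It follows that the elements $\sigma^kb_jb_l^{-1}\sigma^{-k'}$, for $(k,k')\in\Z^2$, are distinct.

Since $\sigma$ acts orthogonally on $V^\perp$, the set
$$I=\{k\ge1:\sgn\ip{\alpha_i}{\sigma^kb_jo}=\epsilon_{ij}\text{ for all }i,j\}$$
has bounded gaps. Let $I_N=I\cap[1,N]$ and $y=\sum_{k\in I_N}\lambda(\sigma^k)$. Then $\|y\|_2^2\le N$. As a trigonometric polynomial, $y$ has modulus at least $|I_N|/2$ on $[-1/N,1/N]$. Hence $\|y\|_p^2\ge cN^{2-2/p}$ for some $c>0$ and all large $N$.

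Let $Z=\{\sigma^kb_j:k\in I_N,\ 1\le j\le q\}$. Lemma \ref{extend} gives $\nu$ and a family $(a_i)$, free over $Z$, with $m_\nu(a_i\sigma^kb_j)=\epsilon_{ij}$ for all $k\in I_N$. For a fixed matrix $Y$ put
$$z_i=\sum_jY_{ij}\,y\lambda(b_j),\qquad x(Y)=\sum_i\lambda(a_i)z_i.$$
We have $T_\nu x(X)=x((\epsilon_{ij}X_{ij}))$. As $N=o(\|y\|_p^2)$, it suffices to prove that
\begin{equation}\label{amplify}
\|x(Y)\|_p^2=\|Y\|_p^2\|y\|_p^2+O(N),
\end{equation}
with a constant that does not depend on $N$.

For $i\ne l$, freeness shows that the products $z^{-1}a_i^{-1}a_lz'$ with $z,z'\in Z$ are distinct. So $z_i^*\lambda(a_i^{-1}a_l)z_l$ has $L^2$ norm $\|z_i\|_2\|z_l\|_2=O(N)$. Let $\mathbf z$ be the column with entries $z_i$. Then $x(Y)^*x(Y)=\mathbf z^*\mathbf z+O(N)$ in $L^2$. Similarly $\|y\lambda(b_jb_l^{-1})y^*\|_2\le N$ for $j\ne l$, so $\mathbf z\mathbf z^*=YY^*\otimes yy^*+O(N)$ in $L^2$. The traces are finite and $p/2\le2$, so both estimates also hold in $L^{p/2}$. Since $\|\mathbf z^*\mathbf z\|_{p/2}=\|\mathbf z\mathbf z^*\|_{p/2}$, this proves \eqref{amplify}.
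\end{proof}

\begin{prop}\label{cusp}
If $\Gamma$ is not cocompact then $\cU(p,K,0)$ is not empty.
\end{prop}

\begin{proof}
Use the upper half-space model with a cusp at $\infty$ and $o=(0,1)$. Then $\Gamma$ contains a group $\Lambda\cong\Z^2$ of Euclidean translations. Let $P_\nu$ be the hemisphere with center $0$ and radius $\sqrt{R^2+1}$, where $R$ is not the length of a vector in $\Lambda$. Up to sign, $m_\nu$ restricts on $\Lambda$ to $k\mapsto\sgn(R-|k|)$. If these multipliers were uniformly bounded on $L^p(\mathbb T^2)$, then by transference \cite[Section 4.3]{Gra} the indicator of a disc would be a multiplier of $L^p(\R^2)$. This contradicts Fefferman's theorem \cite{Fef}.
\end{proof}

\section{Rigidity}

\subsection{Orbits of hyperplanes}

We use the following results from homogeneous dynamics. Part (1) is due to Ratner \cite{Rat} and Shah \cite{Shah}. Part (2) follows from (1) and the theorem of Mozes and Shah \cite{MS}, by which infinitely many distinct closed orbits of $\mathrm{SO}_0(n-1,1)$ equidistribute in $\Gamma\backslash G$; see also \cite[Section 3]{BFMS}. Only (1) is needed for Theorem \ref{main}.

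\begin{thm}[\cite{Rat,Shah,MS}]\label{ratner}
Let $n\ge3$.
\begin{enumerate}[(1)]
\item If $\nu\in\cD$ is not closed, then $\Gamma\nu$ is dense in $\cD$.
\item A proper closed $\Gamma$-invariant subset of $\cD$ is the union of finitely many orbits of closed vectors.
\end{enumerate}
\end{thm}

\begin{thm}\label{unbounded}
Suppose that $\nu$ is not closed, and let $p\in(1,\infty)\setminus\{2\}$. Then $\|m_\nu\|_{p,\cb}=\infty$. Moreover $\|m_\nu\|_p=\infty$ if $p\notin(4/3,4)$, if $n\ge4$, or if $\Gamma$ is not cocompact.
\end{thm}

\begin{proof}
By Theorem \ref{ratner}(1), $\nu$ lies in every nonempty open $\Gamma$-invariant subset of $\cD$. By Lemma \ref{open} it therefore lies in the sets of Theorem \ref{L4} and of Propositions \ref{cb}, \ref{high} and \ref{cusp}, for every $K$. This proves the statements for $2<p\le4$. The remaining exponents follow from (M 3).
\end{proof}

Theorems \ref{bounded} and \ref{unbounded} together prove Theorem \ref{main}. The same argument also controls the norms for closed hyperplanes.

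\begin{cor}\label{finite}
For every $K$, only finitely many $\Gamma$-orbits of vectors $\nu\in\cD$ satisfy $\|m_\nu\|_4\le K$.
\end{cor}

\begin{proof}
Apply Theorem \ref{ratner}(2) to the complement of $\cU(4,K,0)$.
\end{proof}

\subsection{Smooth domains}

For $A\subset\partial\HH^n$ let $C(A)$ be the union of the rays from $o$ to $A$. Let $\Omega\subset\partial\HH^n$ be an open set whose boundary $\Sigma$ is a nonempty compact $C^1$ hypersurface, with $\Omega$ lying locally on one side of it. We say that $E\subset\Gamma$ \emph{represents} $\Omega$ if there is $r$ such that, whenever $d(\gamma o,C(\Sigma))>r$, we have $\gamma\in E$ if and only if $\gamma o\in C(\Omega)$. No condition is imposed on $E$ near $C(\Sigma)$.

\begin{thm}\label{domains}
Let $\Gamma$ be cocompact. Then $\Omega$ is represented by a set $E$ with $\|1_E\|_4<\infty$ if and only if every component of $\Sigma$ is the limit sphere of a closed hyperplane. In that case $E$ can be chosen so that $\|1_E\|_{p,\cb}<\infty$ for all $1<p<\infty$.
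\end{thm}

\begin{proof}
Suppose that the components of $\Sigma$ bound closed hyperplanes. Then $\Omega$ is a finite union of finite intersections of open discs bounded by these components. Let $E$ be the same combination of the corresponding sets $\{m_\nu=1\}$. Each of these has indicator $(m_\nu^2+m_\nu)/2$, so $1_E$ is completely bounded by Theorem \ref{bounded}. A half-space differs from the cone over its disc at infinity only within bounded distance of the cone over its limit sphere. So $E$ represents $\Omega$.

Conversely, suppose that $E$ represents $\Omega$ with constant $r$ and that $K=\|2\cdot1_E-1\|_4$ is finite. Let $Y=\cD\setminus\cU(4,K,\sinh r)$. By Theorems \ref{L4} and \ref{ratner}, $Y=-Y$ is a finite union of orbits of closed vectors. For $z\in\HH^n$ consider the Euclidean norm $|v|_z^2=\ip vv+2\ip vz^2$. Since $Y$ is closed and discrete and $\Gamma$ is cocompact, there is $\epsilon_0\in(0,1]$ such that, for all $z$,
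\begin{equation}\label{gap}
|\mu-\mu'|_z\ge\epsilon_0\quad\text{for distinct }\mu,\mu'\in Y\text{ with }|\mu|_z,|\mu'|_z\le2.
\end{equation}

Fix $\omega\in\Sigma$. Use the upper half-space model with $\omega=0$ and $o=(0,1)$, and let $o_t=(0,e^{-t})$. Let $P_\nu$ be the vertical hyperplane over the tangent space $T_\omega\Sigma$, co-oriented toward $\Omega$. We claim that
\begin{equation}\label{close}
\inf_{\mu\in Y}|\nu-\mu|_{o_t}\to0\quad\text{as }t\to\infty.
\end{equation}
Given a sequence $t\to\infty$, pass to a subsequence and choose $\gamma_t\in\Gamma$ so that $\gamma_t^{-1}o_t$ converges and $\gamma_t^{-1}\nu\to\nu'$. It is enough to show that $\nu'\in Y$, for then we can take $\mu=\gamma_t\nu'$.

Under the dilation by $e^t$, the rays from $o$ converge to vertical lines and $\Sigma$ converges to its tangent space. So on balls of fixed radius about $o_t$, the set $C(\Sigma)$ approaches $P_\nu$ and $C(\Omega)$ approaches its positive side. Now fix $\gamma$ with $|\ip{\nu'}{\gamma o}|>\sinh r$. The points $\gamma_t\gamma o$ stay at bounded distance from $o_t$, and $\ip\nu{\gamma_t\gamma o}\to\ip{\nu'}{\gamma o}$. Hence $2\cdot1_E(\gamma_t\gamma)-1=m_{\nu'}(\gamma)$ for large $t$. If $x$ were a witness for $\nu'\in\cU(4,K,\sinh r)$, then $\lambda(\gamma_t)x$ would contradict the definition of $K$. This proves \eqref{close}.

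Since $|\nu|_{o_t}=1$, it follows from \eqref{gap} and \eqref{close} that for large $t$ there is exactly one $\mu\in Y$ with $|\nu-\mu|_{o_t}<\epsilon_0/2$. It is locally constant in $t$, hence constant, and $|\nu-\mu|_{o_t}\to0$. The vectors whose norm tends to $0$ along a ray to $\omega$ are exactly those on the null line representing $\omega$. So $\partial P_\mu$ passes through $\omega$ and is tangent there to $\partial P_\nu$, and therefore to $\Sigma$.

Thus $\Sigma$ is covered by the countably many closed sets
$$\Sigma_\mu=\{\omega\in\Sigma\cap\partial P_\mu:T_\omega\Sigma=T_\omega\partial P_\mu\},\qquad\mu\in Y/\pm.$$
These sets are disjoint. Indeed, if $\omega\in\Sigma_\mu\cap\Sigma_{\mu'}$, then after a change of sign $\mu-\mu'$ lies on the null line of $\omega$. Applying \eqref{gap} along a ray in $P_\mu$ to $\omega$ gives $\mu=\mu'$.

By Sierpi\'nski's theorem \cite{Sie}, a continuum has no nontrivial partition into countably many closed sets. So each component of $\Sigma$ lies in a single sphere $\partial P_\mu$. Being a closed manifold of the same dimension, it equals that sphere.
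\end{proof}

\subsection{Examples}

The symbol on $\PSL_2(\C)$ considered in \cite{GPX,PG} is
$$m\begin{pmatrix}a&b\\c&d\end{pmatrix}=\sgn\operatorname{Re}(a\bar c+b\bar d).$$
It comes from the plane over the imaginary axis. By Theorem \ref{main}, its restriction to a lattice is bounded on $L^p$ for all $1<p<\infty$ exactly when the lattice meets the stabilizer of this plane in a lattice.

This condition holds for every Bianchi group. Indeed, the determinant one matrices with diagonal entries in $\Z$ and off-diagonal entries in $\sqrt{-D}\,\Z$ preserve the plane and form a conjugate of $\Gamma_0(D)$. On the other hand, a lattice has only countably many closed planes, so the restriction of $m$ to almost every conjugate of any lattice is unbounded on $L^4$. The Weeks manifold contains no immersed closed totally geodesic surface, by \cite[Theorem 5.3.1]{MacR}. For its fundamental group the restriction is therefore unbounded on $L^4$ for every conjugate.

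Finally, Hilbert transforms can detect arithmeticity.

\begin{cor}\label{arith}
Let $\mathcal B=\{\nu\in\cD:\|m_\nu\|_4<\infty\}$. If $\Gamma$ is not arithmetic then $\mathcal B/\Gamma$ is finite. If $\Gamma$ is arithmetic then $\mathcal B$ is either empty or dense.
\end{cor}

\begin{proof}
By Theorem \ref{main}, $\mathcal B$ is the set of closed vectors. Bader, Fisher, Miller and Stover \cite{BFMS} proved that $\Gamma$ is arithmetic if $\Gamma\backslash\HH^n$ contains infinitely many totally geodesic hypersurfaces of finite volume; for closed $3$-manifolds this is also due to Margulis and Mohammadi \cite{MM}. If $\Gamma$ is arithmetic, its commensurator is dense in $G$ and preserves the set of closed vectors.
\end{proof}

\end{document}
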